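\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\f}{\mathfrak f}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\dep}{\operatorname{depth}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defin}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{On global flexibility of rank 2 distributions of maximal growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the complete $h$-principle for rank 2 distributions of maximal growth on any manifold of dimension $n\ge4$. In particular, formally homotopic Engel structures are homotopic through Engel structures, and the same holds for $(2,3,5)$-distributions. Every parallelizable manifold of dimension $n\ge4$ carries a rank 2 distribution of maximal growth, which settles the remaining case of a question of Kazarian and Shapiro.

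The differential relation in question is not ample. With respect to one covector of the annihilator it becomes a linear differential inequality, which has no periodic solutions in the flat model. We deform the flat model, and with it the characteristic curves of the inequality, until such a solution appears. In dimensions 4 and 5 these curves are abnormal extremals, and the oscillations are modelled on the Heisenberg group.

The same method gives the $h$-principle for free maps in the critical dimension on manifolds of dimension at least 2.
\end{abstract}
\maketitle

\section{Introduction}

One step of this paper is related to an idea that was developed for the local equivalence problem of vector distributions. Doubrov and Zelenko \cite{DZ} (see \cite{DZ2} for a recent development) avoid the classification of Tanaka symbols by working with the annihilator. A covector selects a characteristic curve, the distribution is linearized along this curve, and the result is compared with a flat model governed by a rational normal curve. Such a linearization motivates our periodic model in dimensions 4 and 5. No theorem of \cite{DZ} is needed for this.

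Let $D$ be a rank 2 distribution on an $n$-dimensional manifold $M$, and put $D^1=D$, $D^{j+1}=D^j+[D,D^j]$. It has \emph{maximal growth} if at every point the dimensions of the $D^j$ are as large as possible, that is, $2,3,5,8,14,\dots$ until $n$ is reached. For $n=3,4,5$ these are the contact, Engel and $(2,3,5)$-distributions. On open manifolds Gromov's $h$-principle \cite{Gr} reduces their homotopy classification to algebraic topology. On closed 3-manifolds such a reduction is false, by Bennequin's theorem \cite{Be}. The problem is whether similar rigidity occurs in higher dimensions.

Vogel \cite{Vo} constructed Engel structures on all parallelizable 4-manifolds. Casals, P\'erez, del Pino and Presas \cite{CPPP} proved that every formal class, and every family of formal classes, is realized. Classification results were then obtained for loose \cite{CPP} and for overtwisted \cite{PV} Engel structures. These papers leave open whether two formally homotopic Engel structures can fail to be homotopic. For $n=5$, Dave and Haller \cite{DH} determined the formal obstructions and asked about closed manifolds, and an existence theorem has been announced by Adachi \cite{Ad}. Mart\'{\i}nez-Aguirre \cite{MA} proved the $h$-principle for maximal growth in every rank greater than 2. He also showed that in rank 2 the relation is never ample, so that ordinary convex integration does not apply.

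We treat rank 2 in all dimensions $n\ge4$. The rest of the Introduction describes the constructions and states the results.

\subsection{Formal distributions and evaluation maps}
Let $\f$ be the free Lie algebra on two letters $\mathbf1,\mathbf2$, and let $\f_{\le j}$ be the span of brackets of length at most $j$. Define $s\ge3$ by
\[
\dim\f_{\le s-1}<n\le\dim\f_{\le s},
\]
and put $V=\f_{\le s}$, $V'=\f_{\le s-1}$, $k=s-2$. Substituting a pair of vector fields $X=(X_1,X_2)$ for the letters gives, at each point $u$, the \emph{evaluation map}
\[
E_X(u)\colon V\to T_uM,\qquad a\mapsto a(X)(u).
\]
The pair spans a distribution of maximal growth if and only if $E_X$ is everywhere surjective and is injective on $V'$. We denote by $\cO\subset\Hom(V,\R^n)$ the open set of linear maps with these two properties.

Maximal growth thus defines an open subset $\cR$ in the space of $(s-1)$-jets of plane fields on $M$. A section of $\cR\to M$ is called a \emph{formal distribution}. It is \emph{holonomic} if it is the jet of its underlying plane field.

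\subsection{The rational normal curve of principal directions}
We filter $V$ by the depth of nesting of brackets. All steps of this filtration except the last can be handled by convex integration. The last quotient $L\cong S^k\R^2$ is spanned by the brackets
\begin{equation}\label{comb}
(\operatorname{ad}\mathbf2)^i(\operatorname{ad}\mathbf1)^{k-i}[\mathbf1,\mathbf2],\qquad 0\le i\le k.
\end{equation}
A fast oscillation in the direction of a covector $\tau\in D^*$ changes their values by $v\otimes\tau^k$, where $v$ is a vector. So the available directions form the rational normal curve in $\mathbb PL^*$. If $n=\dim V$, maximal growth means that a determinant does not vanish. This determinant is affine in $v$, and one oscillation cannot correct its sign.

\subsection{Deformation of the flat model and of its characteristic curves}
\indent

\textbf{(a) One covector at a time.} Each covector annihilating the brackets of lower depth gives a row of the determinant. If all rows but one are frozen, the determinant becomes a linear differential operator. Its characteristic directions are the points where the hyperplane spanned by the frozen rows meets the rational normal curve. In the flat model the frozen rows are constant, and the operator sends periodic functions to functions of zero mean. Our main step is to deform the frozen rows so that some periodic function is sent to a \emph{positive} one.

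\textbf{(b) The two models.} For $k=1$ the frozen row defines an Engel structure over the Heisenberg group. The characteristic curves are its abnormal extremals, and we deform it so that they focus. For $k\ge2$ we use a resonance of three plane waves, one of which is characteristic.

\textbf{(c) Passage to the manifold.} One such example, combined with oscillations along the rational normal curve, compensates an arbitrary error in the brackets \eqref{comb} (Theorem~\ref{model}). The resulting correction multiplies the evaluation map on the right by an invertible operator. For this reason it does not depend on the Tanaka symbol.

\medskip
\textbf{Main Theorem.} \emph{Let $M$ be a smooth manifold without boundary, of dimension $n\ge4$. The map $D\mapsto j^{s-1}D$ is a weak homotopy equivalence from the space of rank 2 distributions of maximal growth on $M$ to the space of formal distributions.}

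\emph{More precisely, let $P$ be a closed ball and let $\Sigma\subset P\times M$ be closed. Every smooth family of formal distributions parametrized by $P$ and holonomic near $\Sigma$ is homotopic to a holonomic family. The homotopy can be chosen constant near $\Sigma$ and arbitrarily $C^0$-small on the underlying plane fields.}

\subsection{Consequences}
The first two corollaries answer the questions of \cite{CPP,PV,DH} mentioned above, and the question of Kazarian and Shapiro (see \cite{MA}) in rank 2.

\begin{cor}\label{engel}
Two Engel structures are homotopic through Engel structures if and only if they are formally homotopic. In particular, every Engel structure on a closed manifold is homotopic to a loose one and to an overtwisted one. Homotopy classes of $(2,3,5)$-distributions are likewise in bijection with formal classes.
\end{cor}

\begin{cor}\label{par}
Every parallelizable manifold of dimension $n\ge4$ carries a rank 2 distribution of maximal growth.
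\end{cor}

Our second model also applies to a classical problem. A map from a $d$-dimensional manifold to $\R^n$ is \emph{free of order $k$} if its partial derivatives of orders $1,\dots,k$ are linearly independent at every point. This requires $n\ge\binom{d+k}k-1$. Above this critical dimension the $h$-principle is due to Gromov and Eliashberg, and the critical case is posed as a problem in \cite{Gr}. Examples on some closed manifolds were constructed by De Leo \cite{DL}. We know of no earlier proof of the following statement.

\begin{thm}\label{free}
For $d\ge2$ and $k\ge2$, free maps of order $k$ from a $d$-dimensional manifold to $\R^n$, $n=\binom{d+k}k-1$, satisfy the parametric, relative and $C^0$-dense $h$-principle.
\end{thm}

\section{Filtration of brackets by depth}

\subsection{Hall trees and their symbols}
A \emph{tree} is a formal bracket expression in the two letters. Letters have depth $0$, and $\dep[a,b]=1+\max(\dep a,\dep b)$. Let $F_m\subset V$ be the span of the trees of length at most $s$ and depth at most $m$. Then
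\[
F_0=\langle\mathbf1,\mathbf2\rangle,\qquad V'\subset F_{s-2},\qquad F_{s-1}=V.
\]

We define \emph{Hall trees} and a total order on them by induction on depth. The letters are Hall trees, and $\mathbf1<\mathbf2$. A tree $[a,b]$ is a Hall tree if $a<b$ are Hall trees and either $b$ is a letter or $b=[b',b'']$ with $b'\le a$. Trees of smaller depth come first in the order, and those of the same positive depth are ordered arbitrarily. Hall trees form a basis of $\f$ (see \cite[Chapter 4]{Re}, where the opposite order is used).

The \emph{symbol} $\sigma(h)=(\sigma_1(h),\sigma_2(h))$ of a Hall tree is a pair of polynomials whose variables are Hall trees. It is defined by $\sigma(\mathbf1)=(1,0)$, $\sigma(\mathbf2)=(0,1)$ and
\[
\sigma([a,b])=\begin{cases}a\,\sigma(b),&\dep a<\dep b,\\ a\,\sigma(b)-b\,\sigma(a),&\dep a=\dep b.\end{cases}
\]
If $h$ has depth $m$, then $\sigma(h)$ has degree $m$ and involves only proper subtrees of $h$.

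\begin{lem}\label{hall}
\begin{enumerate}
\item The Hall trees of length at most $s$ and depth at most $m$ form a basis of $F_m$.
\item The symbols of the Hall trees of depth $m$ are linearly independent.
\end{enumerate}
\end{lem}

\begin{proof}
(1) It suffices to show that for Hall trees $a<b$ the element $[a,b]$ is a combination of Hall trees greater than $a$ and of depth at most $\dep b+1$. We use induction on the total length and, for a fixed length, descending induction on $a$. If $[a,b]$ is not a Hall tree, then $b=[b',b'']$ with $a<b'<b''$, and
\[
[a,b]=[[a,b'],b'']+[b',[a,b'']].
\]
Expand $[a,b']$ and $[a,b'']$ by the first induction. We obtain brackets of two Hall trees, both greater than $a$ and of depth at most $\dep b$. The second induction applies to these.

(2) Write a Hall tree of depth $m$ as $h=t_m$, where $t_0$ is a letter and $t_j=[a_j,t_{j-1}]$. Then $a_1\le\dots\le a_m$ and $a_j<t_{j-1}$. Let $h'$ be any Hall tree of depth $m$. The terms of $\sigma(h')$ correspond to the chains of subtrees $t'_0,\dots,t'_m=h'$ in which $t'_{j-1}$ is a child of $t'_j$. If $a'_j$ is the other child, the term is $\pm a'_1\cdots a'_m$, placed in the component labelled by the letter $t'_0$.

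Suppose that $t'_0=t_0$ and $a'_1\cdots a'_m=a_1\cdots a_m$. We claim that the two chains coincide. Otherwise let $j$ be the first index with $a'_j\ne a_j$, so that $t'_{j-1}=t_{j-1}$. Let $l>j$ be the first index after $j$ with $a'_l=a_j$. Both children of $t'_{l-1}$ are greater than $a_j$. Indeed, $a'_{l-1}$ is one of $a_j,\dots,a_m$ and differs from $a_j$, while $t'_{l-2}\ge t_{j-1}>a_j$. Hence $t'_l=[a_j,t'_{l-1}]$ is not a Hall tree, a contradiction. Thus each $\sigma(h)$ contains, with coefficient $1$, a term that occurs in no other symbol.
\end{proof}

In particular, the trees \eqref{comb} give a basis of $L=V/F_{s-2}$. Let $\pi\colon V\to L$ be the projection, and let $\iota\colon L\to V$ be the section defined by this basis.

Let $X$ be a pair of vector fields on $\R^n$ and let $h$ be a Hall tree of depth $m\ge1$. Induction on $m$, using $[\xi,\zeta]=\nabla_\xi\zeta-\nabla_\zeta\xi$, gives
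\begin{equation}\label{top}
h(X)=\sum_{i=1}^2\nabla^mX_i\bigl(\sigma_i(h)\bigr)+\text{a polynomial in the $(m-1)$-jet of }X.
\end{equation}
Here $\nabla^mX_i(c_1\cdots c_m)$ means $\nabla^mX_i(c_1(X),\dots,c_m(X))$. The vectors $c_j(X)$ depend only on the $(m-1)$-jet.

For $E\in\cO$, $\tau\in(\R^n)^*$ and $i\in\{1,2\}$, define $\sigma_{i,\tau}\in(F_m/F_{m-1})^*$ as follows. Its value on a Hall tree $h$ of depth $m$ is $\sigma_i(h)$ with each variable $c$ replaced by $\tau(Ec)$.

\begin{lem}\label{span}
For every $E\in\cO$ the functionals $\sigma_{i,\tau}$ span $(F_m/F_{m-1})^*$.
\end{lem}

\begin{proof}
The variables belong to $V'$, on which $E$ is injective. So the numbers $\tau(Ec)$ can be prescribed arbitrarily, and Lemma~\ref{hall} applies.
\end{proof}

\subsection{Reduction to a cube}
Let $\widetilde\cR$ be the set of $(s-1)$-jets of pairs of vector fields whose evaluation map lies in $\cO$.

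\begin{lem}\label{tower}
The evaluation $\widetilde\cR\to\cO$ is a composition of affine bundles.
\end{lem}

\begin{proof}
Let $\mathcal Y_m$ consist of an element $E\in\cO$ together with an $m$-jet whose evaluation on $F_m$ equals $E|_{F_m}$. Then $\mathcal Y_0=\cO$ and $\mathcal Y_{s-1}=\widetilde\cR$. By \eqref{top}, a fiber of $\mathcal Y_m\to\mathcal Y_{m-1}$ is the solution set of an affine equation for the $m$-th derivatives. Its linear part is surjective by Lemma~\ref{span}.
\end{proof}

From now on $\Omega=P\times[-1,1]^n$, and $\Sigma\subset\Omega$ is closed. Points of $\Omega$ are denoted by $u$. All derivatives and brackets are taken along the cube. We consider smooth maps $E\colon\Omega\to\cO$ such that $E=E_X$ near $\Sigma$, where $X=(E\mathbf1,E\mathbf2)$.

\begin{defin}
Such a map is $m$-holonomic if $E=E_X$ on $F_m$ everywhere in $\Omega$. A deformation of $E$ is a homotopy of maps $\Omega\to\cO$ that is constant near $\Sigma$ and changes $X$ by less than a prescribed amount in the $C^0$ norm.
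\end{defin}

\begin{lem}\label{reduce}
Suppose that for $1\le m\le s-1$ every $(m-1)$-holonomic map can be deformed to an $m$-holonomic one. Then the Main Theorem holds.
\end{lem}

\begin{proof}
Consider first a family of formal distributions over $\Omega$. Since $\Omega$ is contractible, the underlying plane field has a frame $X$. At each point, project $X$ orthogonally to a germ of a plane field representing the given jet. This lifts the family to $\widetilde\cR$, and the lift is $j^{s-1}X$ near $\Sigma$. Its evaluation is $0$-holonomic, so it can be deformed to some $E_{X'}$. By Lemma~\ref{tower}, the deformation lifts to a homotopy from our lift to $j^{s-1}X'$, constant near $\Sigma$. Passing to plane fields proves the second assertion of the theorem over $\Omega$.

Now cover $M$ by a locally finite family of compact sets, each in the interior of a coordinate cube, the cubes also forming a locally finite family. Treat the cubes in turn. Each time multiply the homotopy parameter by a cut-off function equal to $1$ near the compact set, and then add the product of $P$ with that set to $\Sigma$. This proves the second assertion. The first follows by taking $\Sigma=\partial P\times M$, since $\cR$ is open and continuous families can be smoothed.
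\end{proof}

\section{Convex integration for brackets of lower depth}\label{lower}

\subsection{Phases and profiles}
Let $G$ be either $\R^d$ or the Heisenberg group $H=\R^3$ with the product
\[
(a,b,c)(x,y,z)=(a+x,\,b+y,\,c+z+ay).
\]
Let $\Gamma$ be the lattice of integer points. Functions on the compact manifold $\Gamma\backslash G$ are called \emph{periodic}. The dilation $\nu\mapsto\lambda\cdot\nu$ is the usual one on $\R^d$, and is $(x,y,z)\mapsto(\lambda x,\lambda y,\lambda^2z)$ on $H$. Dilations are automorphisms, and they map $\Gamma$ into itself for integer $\lambda$.

A \emph{phase} is a smooth map $\Phi\colon U\to G$ defined on an open subset of $\Omega$. Given phases $\Phi_j\colon U_j\to G$, $1\le j\le J$, a \emph{profile} is a smooth function $b(u,\nu_1,\dots,\nu_J)$ on $\Omega\times(\Gamma\backslash G)^J$ that does not depend on $\nu_j$ when $u$ lies outside some compact subset of $U_j$. We put
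\[
b^\eps(u)=b\bigl(u,\eps^{-1}\cdot\Phi_1(u),\dots,\eps^{-1}\cdot\Phi_J(u)\bigr).
\]

Let $G=\R^d$, and let $b=(b_1,b_2)$ be a pair of $\R^n$-valued profiles. The $(m-1)$-jet of $\eps^mb^\eps$ is $O(\eps)$, and its $m$-th derivatives are bounded. Therefore \eqref{top} gives
\begin{equation}\label{osc}
E_{X+\eps^mb^\eps}=E_X+(\cD b)^\eps+O(\eps)\quad\text{on }F_m.
\end{equation}
Here $\cD b$ vanishes on $F_{m-1}$. On a Hall tree $h$ of depth $m$ it equals $\sum_i\sigma_i(h)b_i$, where a variable $c$ acts as the derivative in $(\nu_1,\dots,\nu_J)$ along the vector $(d\Phi_j(c(X)))_{j}$.

\subsection{Ampleness}
We use the fundamental lemma of convex integration in the following form (see \cite[\S2.4.1]{Gr}, \cite{Sp}, \cite{DMN}).

\begin{lem}\label{loops}
Let $Q$ be a compact manifold, possibly with corners, and let $\cU\subset Q\times\R^l$ be an open set containing $Q\times\{0\}$. Let $w\colon Q\to\R^l$ be smooth and vanish near a closed set $Q_0$. Assume that each $w(q)$ lies in the convex hull of the connected component of $0$ in the fiber $\cU_q$. Then there is a smooth family of loops $\gamma_{q,t}\colon\R/\Z\to\cU_q$, $t\in[0,1]$, vanishing for $t=0$ and for $q$ near $Q_0$, such that $\gamma_{q,1}$ has mean $w(q)$.
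\end{lem}

At the lower steps the values of $E$ on the trees \eqref{comb} are still formal, so we are free to change them. This freedom gives the required ampleness.

\begin{lem}\label{ample}
Let $E\in\cO$, and let $\sigma\in V^*$ vanish on $\iota L$. The connected component of $0$ in
\begin{equation}\label{U}
\{(v,C)\in\R^n\times\Hom(L,\R^n): E+v\otimes\sigma+C\pi\in\cO\}
\end{equation}
has dense projection to $\R^n$.
\end{lem}

\begin{proof}
We may assume $\sigma\ne0$. Injectivity on $V'$ fails only for $v$ in an affine subspace $B_1$, which is empty or has dimension $\dim V'-1\le n-2$.

Choose $a\in F_{s-2}$ with $\sigma(a)=1$, and put $T=\R^n/E(F_{s-2}\cap\ker\sigma)$. Surjectivity means that $Ea+v$ and the image of $E\iota+C$ span $T$. In particular, $\dim T\le\dim L+1$.

If $\dim T\le\dim L$, an arbitrarily small $C$ makes the image of $E\iota+C$ span $T$. After that $v$ can move freely in the connected set $\R^n\setminus B_1$.

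If $\dim T=\dim L+1$, the vectors $v$ with $Ea+v=0$ in $T$ form an affine subspace $B_2$ of codimension at least 2. The map sending a basis of $T$ to its first vector is a fiber bundle over $T\setminus\{0\}$. So every path starting at $0$ in the connected set $\R^n\setminus(B_1\cup B_2)$ lifts to \eqref{U}.
\end{proof}

\begin{prop}\label{low}
For $1\le m\le s-2$, every $(m-1)$-holonomic map $E$ can be deformed to an $m$-holonomic one.
\end{prop}

\begin{proof}
By Lemma~\ref{span} and compactness, finitely many functionals $\sigma^j=\sigma_{i_j,\tau_j}$ with constant $\tau_j$ span $(F_m/F_{m-1})^*$ at every point of $\Omega$. Hence
\[
E_X-E=\sum_{j=1}^Jv_j\otimes\sigma^j\quad\text{on }F_m,
\]
with smooth $v_j$ vanishing near $\Sigma$. We extend linear maps from $F_m$ to $V$ by zero on the Hall trees of greater depth.

For $0\le j\le J$ we construct real-valued phases $\Phi_1,\dots,\Phi_j$, a pair of profiles $b$, and a profile $E_j$ with values in $\cO$, such that
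\begin{equation}\label{ind}
E_j=E+\sum_{l\le j}v_l\otimes\sigma^l+\cD b\quad\text{on }F_m.
\end{equation}
We also require that $b$ vanish near $\Sigma$, and that $E_j$ be joined to $E$ by a homotopy of $\cO$-valued profiles which is constant on $F_{m-1}$ and near $\Sigma$. We start from $E_0=E$, $b=0$.

Given $E_{j-1}$, form the sets \eqref{U} for $E_{j-1}$ and $\sigma^j$ over $Q=\Omega\times(\R/\Z)^{j-1}$. The convex hulls of their components through $0$ form an open set, and each of them projects onto $\R^n$ by Lemma~\ref{ample}. A partition of unity gives a section $(v_j,C_j)$ of these hulls that vanishes near $\Sigma$. Lemma~\ref{loops} provides loops $(v^t(\theta),C^t(\theta))$ such that $v^1$ has mean $v_j$.

Let $c$ be the periodic solution of $\partial_\theta^mc=v^1-v_j$ with zero mean. Take $\Phi_j=N\tau_j$, $\nu_j=\theta$, and add $N^{-m}c$ to $b_{i_j}$. This changes $\cD b$ by $(v^1-v_j)\otimes\sigma^j+O(1/N)$. So \eqref{ind} holds for
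\[
E_j=E_{j-1}+v^1\otimes\sigma^j+C^1\pi+O(1/N),
\]
which lies in $\cO$ for large $N$. The homotopy is given by the parameter $t$, followed by a short linear segment.

For $j=J$, formulas \eqref{osc} and \eqref{ind} show that $E_J^\eps$ and $E_{X+\eps^mb^\eps}$ differ on $F_m$ by $O(\eps)$. Since $E_J$ has compact image in $\cO$, a linear homotopy removes this difference for small $\eps$.
\end{proof}

\section{Periodic deformations of flat models}

A \emph{flat model} consists of a group $G$, a vector space $L$, and a differential operator $\cD$ that sends a \emph{potential} on $G$ to an $L^*$-valued function. There are two types.

\textbf{(a)} Let $G=H$, with the left-invariant fields
\[
Y_1=\partial_x,\qquad Y_2=\partial_y+x\partial_z,\qquad Z=[Y_1,Y_2]=\partial_z.
\]
Here $k=1$, $L=\R^2$, a potential is a pair of functions $\vf=(\vf_1,\vf_2)$, and
\begin{equation}\label{rumin}
\cD\vf=(Y_1f-Z\vf_1,\;Y_2f-Z\vf_2),\qquad f=Y_1\vf_2-Y_2\vf_1.
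\end{equation}
These are the $\partial_w$-components of the two brackets of length 3 of the fields $Y_i+\vf_i\partial_w$ on $H\times\R$. The operator is the second order differential of the Rumin complex \cite{Ru}.

\textbf{(b)} Let $G=\R^d$ and $L=S^k\R^d$, with $d,k\ge2$. The $Y_i$ are the coordinate fields, a potential is a function, and $\cD\vf=\nabla^k\vf$.

In both cases $\cD$ is a combination of words of a fixed length $r$ in the $Y_i$, with $r=2$ in (a) and $r=k$ in (b). We shall use two properties of $\cD$.

First, let $\tau\ne0$ be an integer linear form in $x,y$ (in case (b), on $\R^d$), and let $\beta$ be a function of period 1 and mean zero. Then
\begin{equation}\label{wave}
\beta(\tau)\,\tau^k=\cD\vf\quad\text{for a periodic }\vf.
\end{equation}
Indeed, let $B$ be periodic with $B^{(r)}=\beta$. In (b) take $\vf=B(\tau)$. In (a) take $\vf_i=c_iB(\tau)$, where $\tau_1c_2-\tau_2c_1=1$.

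Second, if $\vf(\nu,\nu')$ is periodic in both arguments and $N$ is a large integer, then
\begin{equation}\label{two}
\cD\bigl(\vf(\nu,N\cdot\nu)\bigr)=N^r(\cD_{\nu'}\vf)(\nu,N\cdot\nu)+O(N^{r-1}).
\end{equation}

Put $q=\dim L$. The next proposition is the main step described in the Introduction.

\begin{prop}\label{basic}
In each flat model there are a basis $e_1,\dots,e_q$ of $L^*$ and periodic potentials $\psi_1,\dots,\psi_q$ with the following property. Let $\ell_i^t=e_i+t\cD\psi_i$, and compute determinants in this basis. Then, everywhere on $G$,
\begin{align}
\det(\ell_1^t,\dots,\ell_{q-1}^t,e_q)&>0\qquad(0\le t\le1),\label{B1}\\
\det(\ell_1^1,\dots,\ell_{q-1}^1,\cD\psi_q)&>0.\label{B2}
\end{align}
\end{prop}

We prove it for the two types separately.

\subsection{The case of the Heisenberg group}
A function of $(x,z)$ that has period 1 in $z$ and is supported in $|x|<1/2$ extends uniquely to a periodic function on $H$. Let $\alpha(x),\beta(x)$ be supported in $|x|<1/2$ and satisfy $\beta'=x\alpha$. Let $a(z)$ have period 1 and mean zero, with periodic primitive $\hat a$. The potential $\vf=(-\alpha\hat a,-\beta a)$ has $f=(x\alpha-\beta')a=0$, and therefore
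\begin{equation}\label{slab}
\cD\vf=(\alpha a,\;\beta a').
\end{equation}

Fix a function $\chi(x)$ supported in $|x|<1/2$ and equal to 1 for $|x|\le1/4$. For a constant $K$ put
\[
S=\frac{\sin2\pi z}{2\pi},\qquad\kappa=-K\cos2\pi z,\qquad\omega=1+\kappa S'.
\]
The mean of $\omega$ is $-c$, where $c=K/2-1$. Choose $K$ so large that
\begin{equation}\label{K}
c+S\chi'/x>0\quad\text{everywhere}.
\end{equation}
Next, let $\rho(x)\ge0$ be an even function with integral 1, supported in $|x|\le\eta<1/4$. Put $p(x)=\int_{-1/2}^xt\rho(t)\,dt$. Then $p$ is supported in $|x|\le\eta$, and $|p|\le\eta$.

By \eqref{slab} and \eqref{wave} there are periodic potentials with
\begin{align*}
\cD\psi_1&=(\rho\kappa,\;p\kappa'),\\
\cD\psi_2&=(S\chi'/x,\;\chi S')+\bigl(\rho(\omega+c),\;p\omega'\bigr)+\bigl(c(1-\rho),\;0\bigr)\\
&=(c+S\chi'/x+\rho\omega,\;\chi S'+p\omega')
\end{align*}
for $|x|\le1/2$. Take $e_1=(0,1)$ and $e_2=(1,0)$. Regard elements of $L^*$ as covectors on $\langle Y_1,Y_2\rangle$. Then $\det(\ell_1^t,\ell)=\ell(W^t)$, where
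\[
W^t=(1+tp\kappa')Y_1-t\rho\kappa Y_2
\]
is the characteristic field of the row $\ell_1^t$. Thus we need $e_2$ to be positive on $W^t$, and $\cD\psi_2$ to be positive on $W^1$. Since $\chi=1$ on the support of $\rho$ and $\omega-\kappa S'=1$, we have
\begin{align*}
e_2(W^t)&=1+tp\kappa',\\
\cD\psi_2(W^1)&=(1+p\kappa')(c+S\chi'/x)+\rho\bigl(1+p(\kappa'\omega-\kappa\omega')\bigr).
\end{align*}
The functions $\kappa,\omega$ do not depend on $\eta$, and $|p|\le\eta$. By \eqref{K}, both expressions are positive for small $\eta$. This proves Proposition~\ref{basic} in case (a).\qed

\begin{rem}
This remark explains the choice of $\psi_1$ and is not used in the proofs. The row $\ell_1^t$ defines an Engel structure on $H\times\R$ whose abnormal extremals project to the orbits of $W^t$. For $t=0$, the linearization of the plane $\langle Y_1,Y_2\rangle$ along an orbit is the flat curve $x\mapsto[1:x]$ in the projective line, which never returns to a point. For $t=1$ and $\eta\to0$, the plane $x=0$ acts as a thin lens $y\mapsto y-\kappa(z)$. Points $x_-<0<x_+$ of an orbit with $1/x_+=1/x_--\kappa'$ become conjugate. The return map is the standard map, for which conjugate points destroy the invariant circles when $K$ is large \cite{Ma}. The concentrated fields \eqref{slab} are also reminiscent of the Mikado flows of \cite{DS}.
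\end{rem}

\subsection{The case of the abelian group}
First let $d=k=2$. The determinant of three Hessians is affine along plane waves but is not a null Lagrangian, as observed by Ball, Currie and Olver \cite{BCO}. A resonance of three waves changes its mean, as in \v Sver\'ak's example \cite{Sv}. We need to make such a gain pointwise.

We work with period $2\pi$, which is harmless after rescaling. Write $\cD\vf=(\vf_{xx},\vf_{yy},\vf_{xy})$, and let $e_1,e_2,e_3$ be the standard basis. Put $\alpha=x+y$, $\beta=3x+y$ and
\[
a_1=\cos(2x+y),\qquad a_2=\tfrac1{18}\cos\beta-\tfrac12\cos\alpha,\qquad a_3=\tfrac13\cos\beta+\cos\alpha.
\]
With $a_4$ to be chosen, let
\[
\psi_1=\eta a_1,\qquad\psi_2=\eta a_2,\qquad\psi_3=-\cos x+\eta a_3+\eta^2a_4.
\]
Condition \eqref{B1} holds for small $\eta$. From $a_1\cos x=\frac12(\cos\alpha+\cos\beta)$ we get
\begin{gather*}
\cD\psi_3-\cos x\cdot\ell_1^1=\eta\,(p_1,p_2,0)+\eta^2\cD a_4,\\
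p_1=\cos\alpha-\cos\beta,\qquad p_2=\tfrac16\cos\beta-\tfrac12\cos\alpha.
\end{gather*}
Expanding along the last row gives
\[
\det(\ell_1^1,\ell_2^1,\cD\psi_3)=\eta^2\bigl((a_4)_{xy}-p_1(a_1)_{xy}-p_2(a_2)_{xy}\bigr)+O(\eta^3).
\]
Here
\begin{align*}
-p_1(a_1)_{xy}&=\cos(3x+2y)-\cos(5x+2y),\\
-p_2(a_2)_{xy}=p_2^2&=\tfrac5{36}-\tfrac1{12}\cos2x+\tfrac18\cos2\alpha-\tfrac1{12}\cos(\alpha+\beta)+\tfrac1{72}\cos2\beta.
\end{align*}
All terms involving $y$ are multiples of $\cos(mx+2y)$ with $2\le m\le6$. We cancel them by taking for $a_4$ a combination of the same functions. The determinant becomes $\eta^2(\frac5{36}-\frac1{12}\cos2x)+O(\eta^3)$, which is positive for small $\eta\ne0$.

For general $d$ and $k$, let $x,y$ be two of the coordinates. Choose a basis of $L$ ending with $\partial_x^k$, $\partial_x^{k-2}\partial_y^2$, $\partial_x^{k-1}\partial_y$, and let $e_i$ be the dual basis. Every frequency in the three potentials above has nonzero $x$-component. So they have periodic $(k-2)$-fold primitives in $x$, which we take as $\psi_{q-2},\psi_{q-1},\psi_q$. The other $\psi_i$ are zero. The determinants in \eqref{B1} and \eqref{B2} reduce to those just computed. This proves Proposition~\ref{basic} in case (b).\qed

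\subsection{Compensation of an arbitrary error}
For a potential $\vf$ with values in $L$, the function $\cD\vf$ takes values in $L\otimes L^*=\End L$.

\begin{thm}\label{model}
In each flat model, for every closed ball centered at $0$ in $\End L$, there is a family of periodic $L$-valued potentials $\vf_A$, depending smoothly on $A$ in this ball, such that $\vf_0=0$ and $I+A+\cD\vf_A$ is invertible at every point of $G$.
\end{thm}

\begin{proof}
Call a subspace of $\End L$ \emph{admissible} if the assertion holds with $A$ restricted to this subspace. Let $R\in L$ be the last vector of the basis dual to $e_1,\dots,e_q$.

\emph{Step 1: $R\otimes L^*$ is admissible.} Let $A=R\otimes\ell$, and let $\vf_A$ have components $(t\psi_1,\dots,t\psi_{q-1},\mu\psi_q)$. Then
\[
\det(I+A+\cD\vf_A)=\det(\ell_1^t,\dots,\ell_{q-1}^t,e_q+\ell)+\mu\det(\ell_1^t,\dots,\ell_{q-1}^t,\cD\psi_q).
\]
By \eqref{B1} there is $\delta>0$ such that the first term is positive for $|\ell|\le2\delta$ and all $t\in[0,1]$. Choose a smooth function $t(\ell)\in[0,1]$ equal to $0$ near $0$ and to $1$ for $|\ell|\ge\delta$. Choose a smooth function $\mu(\ell)\ge0$ equal to $0$ for $|\ell|\le\delta$ and to a large constant for $|\ell|\ge2\delta$. By \eqref{B2} the determinant is positive on the given ball.

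\emph{Step 2: $L\otimes\tau^k$ is admissible if $\tau$ is an integer form and $\tau^k(R)\ne0$.} Write $A=(v+\lambda R)\otimes\tau^k$ with $\tau^k(v)=0$. Take functions $\beta_1,\beta_2$ on $\R/\Z$ with mean 1 and disjoint supports. By \eqref{wave} there is a periodic potential $\vf'_A$, linear in $A$, such that
\[
A+\cD\vf'_A=\beta_1(\tau)\,v\otimes\tau^k+R\otimes\ell(\nu),\qquad\ell(\nu)=\lambda\beta_2(\tau(\nu))\,\tau^k.
\]
Using the family from Step 1 on a sufficiently large ball, put
\[
\widetilde\vf_A(\nu)=\vf'_A(\nu)+N^{-r}\vf_{R\otimes\ell(\nu)}(N\cdot\nu).
\]
By \eqref{two}, up to $O(1/N)$ the operator $I+A+\cD\widetilde\vf_A$ is at each point either the unipotent operator $I+\beta_1v\otimes\tau^k$ or one of the operators from Step 1. These lie in a compact subset of $GL(L)$ independent of $N$. So $\widetilde\vf_A$ is the required family for large $N$.

\emph{Step 3.} The integer forms $\tau$ with $\tau^k(R)\ne0$ are Zariski dense, and the Veronese variety lies in no hyperplane. So we can choose such forms with $\End L=\bigoplus_{j=1}^qL\otimes\tau_j^k$. We show by induction that the partial sums are admissible. Let $A=A'+A''$, where $A'$ lies in the sum of the first $j-1$ summands and $A''$ in the $j$-th. Put $T(\nu)=I+A'+\cD\vf_{A'}(\nu)$. Then $T^{-1}A''$ ranges over a bounded subset of $L\otimes\tau_j^k$. Set
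\[
\vf_A(\nu)=\vf_{A'}(\nu)+N^{-r}T(\nu)\,\widetilde\vf_{T(\nu)^{-1}A''}(N\cdot\nu).
\]
By \eqref{two},
\[
I+A+\cD\vf_A=T\bigl(I+T^{-1}A''+(\cD\widetilde\vf_{T^{-1}A''})(N\cdot\nu)\bigr)+O(1/N),
\]
which is invertible for large $N$.
\end{proof}

For $G=\R^2$ we need the theorem with potentials that are pairs. Up to a constant, a periodic function $\vf$ equals $Y_1\vf_2-Y_2\vf_1$, where $(\vf_1,\vf_2)=(-Y_2w,Y_1w)$ and $w$ is the zero mean solution of $(Y_1^2+Y_2^2)w=\vf-\int\vf$. Hence Theorem~\ref{model} also holds for the operator
\begin{equation}\label{curl}
\cD(\vf_1,\vf_2)=\nabla^k(Y_1\vf_2-Y_2\vf_1).
\end{equation}

\section{Brackets of maximal depth}

In this section $E$ is $(s-2)$-holonomic. If $n=4,5$, we take $G=H$ with the operator \eqref{rumin}. If $n\ge6$, we take $G=\R^2$ with the operator \eqref{curl}. Both operators have order $s-1$, and we now denote them by $\cD_0$. The space $L$ of the model is identified with $V/F_{s-2}$ by means of \eqref{comb}.

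\subsection{Horizontal phases}
A phase $\Phi$ is \emph{horizontal} if $\Phi_*X_i=\sum_lg_{il}Y_l$ for a function $g$ with values in $GL(2,\R)$.

\begin{lem}\label{phase}
Every point of $\Omega$ has a neighborhood with a horizontal phase.
\end{lem}

\begin{proof}
For $G=\R^2$, take two linear functions that are independent on $\langle X_1,X_2\rangle$.

Let $G=H$, and extend $X$ slightly beyond $\Omega$. The fields $X_1$, $X_2$ and $X_3=[X_1,X_2]$ are independent, because $E$ is $1$-holonomic. So $X_1$ has local first integrals $y,z$, smooth in the parameter, with $X_2y\ne0$ and $dy\wedge dz(X_2,X_3)\ne0$. Put $x=X_2z/X_2y$ and $\Phi=(x,y,z)$. The form $\theta=dz-x\,dy$ vanishes on $X_1$ and $X_2$, so $\Phi_*X_i=(X_ix)Y_1+(X_iy)Y_2$. Finally, $\det g=-d\theta(X_1,X_2)=\theta(X_3)\ne0$.
\end{proof}

Given horizontal phases $\Phi_j$ with matrices $g^j$, put
\[
\widehat X_i=\sum_{j,l}g^j_{il}(u)\,Y_l^{(j)},
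\]
where $Y_l^{(j)}$ acts on the variable $\nu_j$. These operators send profiles to profiles, and they treat $u$ as a parameter. For a pair $b$ of $\R^n$-valued profiles, define the $\Hom(L,\R^n)$-valued profile $\cD b$ by the formula for $\cD_0$, with $\widehat X_i$ in place of $Y_i$ and $[\widehat X_1,\widehat X_2]$ in place of $Z$.

\begin{lem}\label{osctop}
We have $E_{X+\eps^{s-1}b^\eps}=E_X+(\cD b)^\eps\pi+O(\eps)$.
\end{lem}

\begin{proof}
For $G=\R^2$ this is \eqref{osc} with $m=s-1$.

Let $G=H$, so that $s=3$. Denote by $\cS^m$ the set of finite sums of terms $\eps^lc^\eps$, where $l\ge m$ and $c$ is a profile. By the chain rule, any coordinate derivative maps $\cS^m$ to $\cS^{m-2}$. Since the phases are horizontal,
\[
X_i(c^\eps)\in\eps^{-1}(\widehat X_ic)^\eps+\cS^0.
\]
Put $\xi_i=\eps^2b_i^\eps\in\cS^2$, $X_3=[X_1,X_2]$ and $f=\widehat X_1b_2-\widehat X_2b_1$. The terms $\nabla_{\xi_i}X_j$ and $\nabla_{\xi_i}\xi_j$ lie in $\cS^2$. Hence
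\[
[X_1+\xi_1,X_2+\xi_2]=X_3+\zeta,\qquad\zeta\in\eps f^\eps+\cS^2.
\]
In the next bracket, the terms $\nabla_{\xi_i}\zeta$, $\nabla_\zeta\xi_i$, $\nabla_\zeta X_i$ and $\nabla_{\xi_i}X_3$ all lie in $\cS^1$. Modulo $\cS^1$ we therefore have
\begin{align*}
[X_i+\xi_i,X_3+\zeta]-[X_i,X_3]&\equiv X_i\zeta-(X_1X_2-X_2X_1)\xi_i\\
&\equiv\bigl(\widehat X_if-[\widehat X_1,\widehat X_2]b_i\bigr)^\eps,
\end{align*}
where the $X_i$ act on vector functions componentwise.
\end{proof}

\subsection{The last deformation}
A phase ceases to be horizontal when $X$ is perturbed. For this reason we first combine the corrections from all charts into one profile, and then perturb $X$ only once.

\begin{prop}\label{high}
Every $(s-2)$-holonomic map $E$ can be deformed to an $(s-1)$-holonomic one.
\end{prop}

\begin{proof}
Write $E_X-E=\Delta\pi$, where $\Delta\colon\Omega\to\Hom(L,\R^n)$ vanishes near $\Sigma$. By Lemma~\ref{phase}, choose horizontal phases on open sets $U_1,\dots,U_J$ covering $\Omega$. Let $\chi_j$ be a subordinate partition of unity.

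We construct by induction on $j$ a pair of profiles $b$, depending on the first $j$ phases and vanishing near $\Sigma$, such that
\[
E_j=E+\bigl((\chi_1+\dots+\chi_j)\Delta+\cD b\bigr)\pi
\]
takes values in $\cO$. We also require that $E_j$ be joined to $E$ by a homotopy of $\cO$-valued profiles which is constant on $F_{s-2}$ and near $\Sigma$. For $j=0$ take $b=0$.

Suppose that $E_{j-1}$ is constructed. Let $E^+=E_{j-1}^*(E_{j-1}E_{j-1}^*)^{-1}$ be its right inverse, for a fixed inner product on $V$. Put
\[
B=\chi_jE^+\Delta\in\Hom(L,V).
\]
Let $g=g^j(u)$. Replacing $Y_i$ by $\sum_lg_{il}Y_l$ and $\vf_i$ by $\sum_lg_{il}\vf_l$ in \eqref{rumin} or \eqref{curl} turns $\cD_0\vf$ into $(\cD_0\vf)g_*$. Here $g_*\in GL(L)$ is $\det g$ times the operator induced by $g$ on $S^k\R^2$. Put $A=g_*\pi Bg_*^{-1}$, and take the family $\vf_A=(\vf_{A,1},\vf_{A,2})$ of Theorem~\ref{model} for a ball containing all values of $A$.

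Replace $\Phi_j$ by $N\cdot\Phi_j$, which multiplies its contribution to $\widehat X_i$ by $N$. Add to $b_i$ the profile
\[
N^{1-s}\sum_lg_{il}\,E_{j-1}\,\iota\,g_*^{-1}\vf_{A,l}(\nu_j).
\]
It vanishes wherever $\chi_j\Delta=0$, because $\vf_0=0$. In the resulting change of $\cD b$, every term in which some derivative falls on $\nu_1,\dots,\nu_{j-1}$ is $O(1/N)$. Therefore
\[
E_j=E_{j-1}T+O(1/N),\qquad T=I_V+\bigl(B+\iota\,g_*^{-1}(\cD_0\vf_A)g_*\bigr)\pi.
\]
The operator $T$ is the identity on $F_{s-2}\supset V'$. On $L$ it induces the invertible operator $g_*^{-1}(I+A+\cD_0\vf_A)g_*$. Hence $E_{j-1}T\in\cO$. Since $E_{j-1}T$ does not depend on $N$ and has compact image, $E_j\in\cO$ for large $N$. To get the homotopy from $E_{j-1}$ to $E_j$, replace $B,A$ in $T$ by $tB,tA$ with $0\le t\le1$, and finish with a short linear segment.

For $j=J$, Lemma~\ref{osctop} gives $E_{X+\eps^{s-1}b^\eps}=E_J^\eps+O(\eps)$. Substituting the phases into the homotopy of profiles joins $E$ to $E_J^\eps$. For small $\eps$, a linear homotopy in $\cO$ joins $E_J^\eps$ to $E_{X+\eps^{s-1}b^\eps}$.
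\end{proof}

\subsection{The case of free maps}
We prove Theorem~\ref{free}. As in Lemma~\ref{reduce}, it suffices to work over $P\times[-1,1]^d$. Put
\[
F_m=\bigoplus_{j=1}^mS^j\R^d,\qquad V=F_k,\qquad V'=F_{k-1},\qquad L=S^k\R^d.
\]
Then $n=\dim V$, and $\cO$ is the set of isomorphisms $V\to\R^n$. A formal solution is a map $f$ to $\R^n$ together with a map $E$ to $\cO$. It is holonomic if $E=E_f$, where $E_f(\partial^\alpha)=\partial^\alpha f$.

Formula \eqref{osc} holds with the symbols $\tau^m$, which span $(F_m/F_{m-1})^*$. Lemma~\ref{ample} holds with $F_{k-1}$ in place of $F_{s-2}$, by the same proof. So the proof of Proposition~\ref{low}, applied for $m=1,\dots,k-1$, achieves $E_f-E=\Delta\pi$.

Put $B=E^{-1}\Delta$ and $A=\pi B$. Take $\vf_A$ from Theorem~\ref{model} in case (b), with the coordinates of the cube as the phase. The map $f'=f+\eps^k(E\iota\vf_A)^\eps$ satisfies
\[
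E_{f'}=E\bigl(I_V+(B+\iota\nabla^k\vf_A)^\eps\pi\bigr)+O(\eps).
\]
As in Proposition~\ref{high}, it is free for small $\eps$, and replacing $B,A$ by $tB,tA$ gives the required homotopy.\qed

\medskip
We conclude with the statements about distributions. Propositions~\ref{low} and~\ref{high} verify the hypothesis of Lemma~\ref{reduce}, and this proves the Main Theorem. Corollary~\ref{engel} follows, since every formal class on a closed 4-manifold contains loose and overtwisted Engel structures \cite{CPP,PV}. For Corollary~\ref{par}, a trivialization of $TM$ turns any element of $\cO$ into a bundle map $M\times V\to TM$. The tower of Lemma~\ref{tower} does not depend on coordinates, so this map lifts to a formal distribution, to which the Main Theorem applies.

\end{document}
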